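\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bx}{\mathbin{\square}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}

\title{Coupon Colorings of Cartesian Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em coupon coloring number} $\chi_c(G)$ is the largest number of colors that can be placed on the vertices of a graph $G$ so that each vertex has a neighbor of every color. It is at most the minimum degree $\delta(G)$, and is often much smaller. We prove that this bound is asymptotically attained by Cartesian powers: every graph $G$ without isolated vertices has $\chi_c(G^n)\sim n\delta(G)$ as $n\to\infty$. The case of complete graphs is the coupon coloring half of a conjecture of Chen, Kim, Tait and Verstraete. The directed form of our theorem shows that the Tur\'an density $t(r+1,r)$ is asymptotic to $1/r$. We also prove that the product of any two $d$-regular graphs has coupon coloring number of order $d$.
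\end{abstract}

\section{Introduction}

In a vertex coloring of a graph $G$, a vertex $v$ {\em sees} the colors that occur in its neighborhood $\Gamma(v)$. A coloring with $k$ colors in which each vertex sees all of them is a {\em $k$-coupon coloring}, and the largest possible $k$ is the {\em coupon coloring number} $\chi_c(G)$, also known as the total domatic number. Clearly $\chi_c(G)\le\delta(G)$.

\medskip

This bound is usually far from the truth. There are graphs of arbitrarily large minimum degree with $\chi_c(G)=1$. Chen, Kim, Tait and Verstraete~\cite{CKTV} showed that $\chi_c(G)\ge(1-o(1))d/\log d$ for $d$-regular graphs and that this is sharp for almost all of them (see also Feige, Halld\'orsson, Kortsarz and Srinivasan~\cite{FHKS}). The standard examples that attain the bound come from algebra, such as the cubes colored by cosets of Hamming codes. In this paper we show that a product structure alone is enough to attain it asymptotically.

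\medskip

We also allow digraphs, without loops or parallel arcs. There $\Gamma(v)$ is the out-neighborhood of $v$, $\delta$ is the minimum out-degree and $\Delta$ is the maximum in-degree. In the {\em Cartesian product} $G_1\bx\cdots\bx G_n$, the neighbors of $(x_1,\dots,x_n)$ are obtained by replacing one entry $x_j$ with a member of $\Gamma(x_j)$. Both $\delta$ and $\Delta$ are additive over the factors. We write $G^n$ for the product of $n$ copies of $G$.

\subsection{Coupon coloring products}

It was conjectured in~\cite{CKTV} that the Hamming graph $H_{n,q}=K_q^n$ has coupon coloring number and injective coloring number asymptotic to $(q-1)n$. For $q=2,3$ the injective statement is due to \"Osterg\aa rd~\cite{O}. For prime powers $q$, Kabatyanskii and Panchenko~\cite{KP} constructed dominating sets in $H_{n,q}$ of asymptotically optimal size, and a recent preprint~\cite{bin} does this for binary covering codes of each fixed radius. Francis and Rajendraprasad~\cite{FR} give further bounds on $\chi_c$ for products. Our main theorem applies to products of arbitrary graphs, provided no factor carries much of the degree.

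\begin{theorem}\label{main}
For all $\eps,\kappa>0$ there exists $\eta>0$ with the following property. Let $G=G_1\bx\cdots\bx G_n$ be a product of graphs or digraphs with $\delta(G)=D\ge1$ and $\Delta(G)\le D^\kappa$. If $\delta(G_i)\le\eta D$ for every $i$, then
\[ \chi_c(G)\ge(1-\eps)D. \]
\end{theorem}

\begin{corollary}\label{powers}
For every graph $G$ without isolated vertices, $\chi_c(G^n)\sim n\delta(G)$ as $n\to\infty$. The convergence is uniform over all regular graphs $G$. In particular, $\chi_c(H_{n,q})\sim(q-1)n$ uniformly in $q\ge2$.
\end{corollary}

The hypothesis on the factors cannot be dropped. A dominating set of $G\bx K_2$ projects to a dominating set of $G$, so $\chi_c(G\bx K_2)=O(d/\log d)$ for a random $d$-regular graph $G$ (see~\cite{AW}). However, two factors of equal degree already remove the logarithm.

\begin{theorem}\label{two}
Fix $\kappa>0$. If $G$ and $H$ are graphs or digraphs with $\delta\ge d$ and $\Delta\le d^\kappa$, then $\chi_c(G\bx H)\ge(1/40-o(1))d$ as $d\to\infty$.
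\end{theorem}

The last question in~\cite{CKTV} asks how $\chi_c(G\bx G)$ is related to $\chi_c(G)$. For $d$-regular graphs, Theorem~\ref{two} says that $\chi_c(G\bx G)$ has order $d$ whatever the value of $\chi_c(G)$. We prove Theorem~\ref{two} in Section~\ref{sectwo} and Theorem~\ref{main} in Section~\ref{secmain}.

\subsection{Tur\'an systems}

The {\em Tur\'an number} $T(n,r+1,r)$ is the smallest size of a family of $r$-subsets of $[n]$ such that each $(r+1)$-subset contains a member of the family. The {\em Tur\'an density} $t(r+1,r)$ is the limit of $T(n,r+1,r)/\binom nr$ as $n\to\infty$. Each $r$-set lies in $n-r$ sets of size $r+1$, so $T(n,r+1,r)\ge\binom nr/(r+1)$.

\medskip

Upper bounds on $t(r+1,r)$ of order $(\log r)/r$ were given by Frankl and R\"odl~\cite{FRo} and Sidorenko~\cite{S}, among others, and de Caen~\cite{dC} conjectured that $r\cdot t(r+1,r)\to\infty$. Pikhurko~\cite{P} disproved this by showing that $t(r+1,r)\le4.911/(r+1)$ for large $r$. Theorem~\ref{main} determines the asymptotic value.

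\begin{theorem}\label{turan}
As $r\to\infty$, uniformly in $n>r$,
\[ T(n,r+1,r)=\frac{1+o(1)}{r}\binom nr. \]
In particular, $t(r+1,r)\sim1/r$.
\end{theorem}

Taking complements, the $(k-1)$-subsets of $[n]$ can be covered by $(1+o(1))\binom n{k-1}/k$ sets of size $k$ whenever $n-k\to\infty$. For fixed $k$ this is a case of R\"odl's theorem~\cite{R}.

\medskip

An {\em asymmetric covering code} of radius one is a family of subsets of $[n]$ such that every subset is obtained from a member by adding at most one element. Cooper, Ellis and Kahng~\cite{CEK} showed that the smallest one has size $\Theta(2^n/n)$.

\begin{corollary}\label{asym}
The smallest asymmetric covering code of length $n$ and radius one has size $(2+o(1))2^n/n$.
\end{corollary}

\section{Coupon coloring subsets}

{\bf Proof of Theorem \ref{turan}.} Only the upper bound needs proof. Fix $\eps>0$, take $\eta$ from Theorem~\ref{main} with $\kappa=5$, and fix an integer $m\ge1/\eta$. Let $d=\lfloor(1-\eps)r/m\rfloor$ and let $X$ be the union of disjoint sets $X_1,\dots,X_m$ of size $r^4$. Define a digraph $G_j$ on the subsets of $X_j$. The out-neighbors of $S$ are obtained by deleting one element if $|S|\ge d$, and by adding one element otherwise.

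The vertices of $G=G_1\bx\cdots\bx G_m$ are the subsets of $X$. For large $r$ we have $\delta(G_j)=d$ and $\Delta(G)\le mr^4\le(md)^5$. So $G$ has a $k$-coupon coloring with $k\ge(1-\eps)md$.

Choose a map $\phi:[n]\to X$ and a color $c$ uniformly at random. Keep an $r$-set $e\subset[n]$ if $\phi$ is not injective on $e$, or some $X_j$ receives fewer than $d$ points of $e$, or $\phi(e)$ has color $c$. If an $(r+1)$-set has one of the first two properties, then so does one of its $r$-subsets. Otherwise all out-neighbors of its image are $r$-subsets of that image, and one of them has color $c$. Thus every $(r+1)$-set contains a kept set. By the Chernoff Bound, each $r$-set is kept with probability at most
\[ \frac{r^2}{mr^4}+me^{-\Omega(r)}+\frac1k\le\frac{1+o(1)}{(1-\eps)^2r}. \]
Since $\eps$ is arbitrary, the theorem follows. \qed

\bigskip

{\bf Proof of Corollary \ref{asym}.} Take the families from Theorem~\ref{turan} for $|r-n/2|\le n^{2/3}$, together with all $o(2^n/n)$ sets of other sizes. For the lower bound, all but $o(2^n)$ sets have size at least $n/2-n^{2/3}$, and a member covering one of these covers at most $(1/2+o(1))n$ sets. \qed

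\section{Probabilistic tools}

We use three standard results.

\begin{theorem}{\rm\cite{AS}} {\bf (Lov\'asz Local Lemma.)}
Suppose each of finitely many events has probability at most $\rho$ and is mutually independent of all but at most $b$ of the others. If $e\rho(b+1)\le1$, then some outcome avoids them all.
\end{theorem}

\begin{theorem}{\rm\cite{JLR}} {\bf (Chernoff Bound.)}
If $Y$ is a sum of independent Bernoulli variables and has mean $\mu$, then $\mathbb P(|Y-\mu|\ge t)\le2\exp(-t^2/(2\mu+t))$ for $t>0$.
\end{theorem}

\begin{theorem}\label{bdd}{\rm\cite{M}} {\bf (Bounded differences.)}
Let $Y$ be a function of $d$ independent variables, such that changing one variable changes $Y$ by at most $b$. Then $\mathbb P(|Y-\mathbb EY|\ge t)\le2\exp(-2t^2/(b^2d))$ for $t>0$.
\end{theorem}

If all out-degrees are $d$ and $\Delta\le d^\kappa$, then an out-neighborhood meets at most $d^{\kappa+1}$ others. This gives the form of the local lemma that we need most often.

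\begin{corollary}\label{local}
In a digraph with all out-degrees $d\ge6$ and $\Delta\le d^\kappa$, attach independent random variables to the vertices. For each vertex $v$, let $E_v$ be an event of probability at most $d^{-\kappa-2}$ that is determined by the variables on $\Gamma(v)$. Then some outcome avoids all the $E_v$.
\end{corollary}

\section{Proof of Theorem \ref{two}}\label{sectwo}

Using one factor of a product to cover what the other has missed is a familiar device for a single covering~\cite{CEK,KSV,P}. Here the two factors repair each other repeatedly, and for all colors at once. The alternation resembles protocols for sparse set disjointness~\cite{ST}. By deleting arcs, assume that all out-degrees in $G$ and $H$ equal $d$.

\bigskip

{\bf Batches and slots.} Let $B_r=2^{r(r+1)}$ for $r\ge-1$, and let $R$ be least with $2^R\ge(\kappa+3)\log d$. Then $B_R=o(d)$. Let $k$ be the largest multiple of $B_R$ not exceeding $d/40$. Arrange $k$ colors into nested {\em batches} of levels $0,\dots,R$. A batch of level $0$ is a single color, and a batch of level $r\ge1$ is the union of $4^r$ batches of level $r-1$, called its children. So a batch of level $r$ has $B_r$ colors. We give it $B_{r-1}$ {\em slots}.

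Independently assign to each vertex of $G$ and $H$ a slot and a sign in $\{+,-\}$, where each signed slot of level $r$ has probability $10\cdot2^r/d$. These probabilities sum to at most $(20k/d)\sum_r2^{-r}\le1$. With the remaining probability the vertex gets the sign $+$ and no slot.

A vertex $x$ {\em misses} a slot if, for some sign, no member of $\Gamma(x)$ has that slot and sign. It {\em fails} a batch if it misses one of the slots of that batch or fails at least two of its children.

Define a witness for a batch to be either one of its signed slots, or the union of witnesses for two distinct children. If $x$ fails the batch, then $\Gamma(x)$ avoids some witness. The probability of avoiding a given witness is at most the product of $\exp(-10\cdot2^i)$ over its members, where $i$ is the level of the member. The sum $f_r$ of these products for a batch of level $r$ satisfies $f_0=2e^{-10}$ and
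\[ f_r\le\tfrac12\,16^rf_{r-1}^2+2B_{r-1}\exp(-10\cdot2^r). \]
By induction $f_r\le16^{-r-2}\exp(-2^r)$, since each term on the right is at most half of this. So $x$ fails some batch of level $R$ with probability at most $kf_R\le d^{-\kappa-2}$. By Corollary~\ref{local}, we can fix the assignment so that no vertex fails a batch of level $R$.

\bigskip

{\bf The coloring.} Each vertex $x$ of $G$ or $H$ defines a coloring $g_x$ of the slots. The slot of a single color gets that color. If $x$ does not fail a batch of level $r\ge1$ but fails one of its children, then that child is unique, and its $B_{r-1}$ colors are placed on the $B_{r-1}$ slots of the batch. Color $(x,y)$ with $g_y(\text{slot of }x)$ if the signs of $x$ and $y$ agree, and with $g_x(\text{slot of }y)$ if they differ. Unspecified colors are arbitrary.

Consider a vertex $(x,y)$ and a color $c$. Suppose $x$ does not fail $\{c\}$. Then some $u\in\Gamma(x)$ has the slot of $c$ and the sign of $y$, and $(u,y)$ has color $c$.

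Otherwise, take the largest batch containing $c$ that $x$ or $y$ fails. It has a parent, which neither of them fails. If $y$ fails the batch, then $g_y$ takes the value $c$ on a slot of the parent. Some $u\in\Gamma(x)$ has this slot and the sign of $y$, and $(u,y)$ has color $c$. If $x$ fails the batch, use in the same way a member of $\Gamma(y)$ whose sign is opposite to that of $x$. So this is a $k$-coupon coloring. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

Most of the work is in the following approximate statement.

\begin{lemma}\label{near}
For all $\eps,\kappa>0$ there exist $m$ and $d_0$ with the following property. If $G_1,\dots,G_m$ are digraphs with all out-degrees $d\ge d_0$ and with $\Delta\le d^\kappa$, then $G_1\bx\cdots\bx G_m$ has a coloring with at most $(1+\eps)md$ colors in which every vertex sees at least $(1-\eps)md$ colors.
\end{lemma}

We color in $L$ small rounds, as in R\"odl's nibble~\cite{R}. A vertex should receive a color that its in-neighbors do not yet see, but there are too many of them to expect that such a color exists. We therefore make the color of a vertex in an early round ignore a few of its coordinates, except for their labels, which take boundedly many values. These are the coordinates along which later rounds supply colors. A vertex then has to respect only a bounded number of lists, and a positive fraction of the colors lies in all of them.

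Many such processes run side by side, and they must share out both the vertices and the colors. For this we use the fact that the lines through the origin almost partition $\F_p^2$, which also underlies Hamming codes and the coverings in~\cite{BL,KP}.

\begin{lemma}\label{select}
Let $p$ be prime and let $I_1,\dots,I_n$ be disjoint nonempty proper subsets of $[m]$, where $1\le n\le p$. There is a surjective linear map $\sigma=(\sigma_0,\sigma_1):\F_p^m\to\F_p^2$ such that the form $\sigma_0+i\sigma_1$ has nonzero coefficients exactly outside $I_i$, for each $i\in[n]$. Two of these forms vanish together only where $\sigma=0$.
\end{lemma}

\begin{proof}
Send the $j$th basis vector to $(-i,1)$ if $j\in I_i$, and to $(1,0)$ if $j$ is in none of the sets. The map is onto because $\sigma_1$ involves the coordinates in $I_1$, while the nonzero form $\sigma_0+\sigma_1$ does not. The other claims are immediate.
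\end{proof}

We now prove Lemma~\ref{near}. It is enough, for $\eps<1/20$, to use at most $(1+2\eps)md$ colors and have every vertex see $(1-11\eps)md$ of them. Let $q=\lceil1/\eps\rceil$, let $p\ge4/\eps$ be a prime that is large in terms of $\eps$, and let $L=\lceil(p/\eps)^q\rceil$. Let $m$ be large in terms of these, and let $p'$ be a prime between $\sqrt m$ and $2\sqrt m$. Put
\[ V_i=\binom mi(q-1)^i,\qquad P=\Bigl\lfloor\frac{p'V_L}{pV_{L-1}}\Bigr\rfloor,\qquad K=\Bigl\lfloor\frac{Lpd}{(1-\eps)qp'}\Bigr\rfloor. \]
We use $P$ disjoint {\em palettes} of $K$ colors each. Since $V_L/V_{L-1}=(m-L+1)(q-1)/L$, for large $m$ and then large $d$ we have
\begin{equation}\label{total}
(1-\eps)md\le PK\le(1+2\eps)md.
\end{equation}

\medskip

{\bf The centers.} This step does not involve the digraphs. Call the elements of $[q]^m$ {\em words}. A {\em center} is a word together with a palette. For a word $t$ and a center $z$, let $I(t,z)$ be the set of coordinates where the two words differ, so that $|I(t,z)|$ is their distance. We choose a set of centers with two properties.
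\begin{itemize}
\item[(a)] Each word $s$ has at most $p'$ centers at distance $L-1$. After at most $\eps p'$ of them are discarded, the sets $I(s,z)$ are pairwise disjoint. The remaining centers are {\em admitted} at $s$.
\item[(b)] For each word $t$, at least $(1-\eps)P$ palettes are {\em full} at $t$. This means that the palette has between $(1-2\eps)p$ and $p$ centers $z$ at distance $L$ from $t$, and their sets $I(t,z)$ are pairwise disjoint.
\end{itemize}

Select each possible center independently with probability $(1-\eps)p/V_L$. The number of centers at distance $L-1$ from $s$ has mean at most $(1-\eps)p'$, so it exceeds $p'$ with probability $e^{-\Omega(p')}$. Condition on this number, assuming it is at most $p'$, and reveal the centers one at a time. Each set $I(s,z)$ meets an earlier one with conditional probability $O(p'/m)$. So (a) fails at $s$ with probability $e^{-\Omega(\sqrt m)}$.

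A palette is full at $t$ with probability at least $1-\eps/2$, by the Chernoff Bound and because the expected number of intersecting pairs is at most $p^2L^2/m$. The palettes are independent and $P\ge m$, so (b) fails at $t$ with probability $e^{-\Omega(m)}$. Each of these events is independent of all but $m^{O(1)}$ others. The local lemma now gives (a) and (b).

For each word $s$, apply Lemma~\ref{select} over $\F_{p'}$ to the sets $I(s,z)$ of the admitted centers, if there are any, and add an independent uniformly random constant vector to $\sigma$. This gives affine forms $f_{s,z}$ on $\F_{p'}^m$. For a discarded center, let $f_{s,z}$ be the sum of the coordinates outside $I(s,z)$.

Say that $s$ is {\em spoiled} for $(t,\xi)\in[q]^m\times\F_{p'}^m$ if it differs from $t$ in exactly one coordinate $j$, and the forms of two centers admitted at $s$ both vanish at some vector agreeing with $\xi$ outside $j$. This has probability at most $1/p'$, independently for different $s$. Since $(qp')^m2^{qm}(p')^{-2m}<1$, we can fix the constants so that
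\begin{itemize}
\item[(c)] at most $2m$ words are spoiled for any $(t,\xi)$.
\end{itemize}

Finally, for each word $t$ and each palette full at $t$, apply Lemma~\ref{select} over $\F_p$ to the centers in (b). This gives linear forms $g_{t,z}$ on $\F_p^m$. For every other center $z$ at distance $L$ from $t$, let $g_{t,z}$ be the sum of the coordinates outside $I(t,z)$. In all cases, $f_{s,z}$ and $g_{t,z}$ involve exactly the coordinates outside $I(s,z)$ and $I(t,z)$ respectively.

From now on all of this is fixed and $d\to\infty$. All estimates are uniform over the digraphs and the objects defined from them.

\bigskip

{\bf Types and names.} Take the $G_j$ to be vertex-disjoint. Give each of their vertices $v$ a {\em type}
\[ (\lambda(v),\xi(v),\psi(v))\in[q]\times\F_{p'}\times\Z_{L!}, \]
and call $\lambda(v)$ its {\em label}. By the Chernoff Bound and Corollary~\ref{local}, we can arrange that each type occurs
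\begin{equation}\label{types}
(1+o(1))\frac{d}{qp'L!}=(1+o(1))\frac{\nu K}{L!}
\end{equation}
times in each out-neighborhood, where $\nu=(1-\eps)/(pL)$. By greedy coloring, also give each vertex a {\em name} from a set of size $d^{O(1)}$, so that the members of each out-neighborhood have distinct names. We include in the name of $v$ its type and the index of its factor.

\bigskip

{\bf Tasks and sources.} To {\em erase} a coordinate of a vertex of the product is to replace that entry by its label. A {\em pattern} $w$ is a vertex of the product with some coordinates erased, and its word is the result of erasing all of them.

A {\em task of level $r$}, for $0\le r\le L$, is a triple $T=(z,w,J)$. Here $w$ is a pattern whose word $t$ is at distance $L$ from the center $z$, the sequence $J=(j_1,\dots,j_L)$ is an ordering of $I(t,z)$, and the erased coordinates are $j_{r+1},\dots,j_L$. The {\em prefix} of $T$ is $(z;j_1,w_{j_1},\dots,j_r,w_{j_r})$. Its {\em outer part} is $(w_j)_{j\notin J}$, and its {\em base} consists of $J$ and the outer part.

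A {\em source of level $r$}, for $1\le r\le L$, is a triple $X=(z,w,J')$. Here the word $s$ of $w$ is at distance $L-1$ from $z$, the sequence $J'=(j_1,\dots,j_{r-1},j_{r+1},\dots,j_L)$ is an ordering of $I(s,z)$, and the erased coordinates are $j_{r+1},\dots,j_L$. Its prefix is $(z;j_1,w_{j_1},\dots,j_{r-1},w_{j_{r-1}})$ and its outer part is $(w_j)_{j\notin J'}$. For given $s$ and $z$ there are $L!$ pairs $(r,J')$, which we number by $\Z_{L!}$. The source is {\em active} if
\[ f_{s,z}(\xi(w))=0\quad\text{and}\quad\sum_{j\notin J'}\psi(w_j)\text{ is the number of }(r,J'). \]
Both conditions involve only the outer part.

For a source $X$ of level $r$ and $j\notin J'$, let $\mathcal S(X,j)$ consist of the $q-1$ tasks of level $r-1$ obtained by inserting $j$ in position $r$ of $J'$ and replacing $w_j$ by a label other than $z_j$. They have the same prefix as $X$.

For a task $T$ of level $r\ge1$, write $v=w_{j_r}$. Let $\mathcal S(T)$ consist of the $q-1$ tasks of level $r-1$ obtained by replacing $v$ with a label other than $z_{j_r}$. Let $T^-$ be the one with the label $\lambda(v)$. For each $u\in\Gamma(v)$ with label $z_{j_r}$, replacing $v$ by $u$ and deleting $j_r$ from $J$ gives a source $X_{T,u}$ of level $r$, and $\mathcal S(X_{T,u},j_r)=\mathcal S(T)$. The active sources among these are the {\em suppliers} of $T$. They correspond to exactly one type of $u$, so their number is given by (\ref{types}).

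We will give each task a list $A(T)$ of colors from the palette of its center. Once the lists of level $r-1$ are known, each source $X$ of level $r$ chooses a color
\[ c(X)\in C(X):=\bigcap_{j\notin J'}\ \bigcap_{S\in\mathcal S(X,j)}A(S), \]
and each task $T$ of level $r$ gets the list
\[ A(T)=A(T^-)\setminus\{c(X):X\text{ is a supplier of }T\}. \]

A nonempty set $\mathcal F$ of tasks with a common prefix is {\em separated} if each $L$-subset of $[m]$ underlies at most two of its bases, and whenever there are two, their outer parts have different sequences of names. Distinct tasks with the same prefix and base have different words. So each word occurs at most twice in $\mathcal F$, and $|\mathcal F|\le2q^m$.

Define
\[ \alpha_0=\frac1p,\qquad\beta_r=\alpha_{r-1}^{q-1},\qquad\theta_r=1-e^{-\nu/\beta_r},\qquad\alpha_r=\alpha_{r-1}-\theta_r\beta_r. \]
Since $\theta_r\beta_r\le\nu$, we have $\alpha_r\ge\eps/p$ for $r\le L$. The choice of $L$ then gives $\nu/\beta_r\le\eps$, so $\theta_r\beta_r\ge(1-\eps)\nu$ and
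\begin{equation}\label{used}
\alpha_0-\alpha_L\ge(1-\eps)^2/p.
\end{equation}
We maintain two properties for $r=0,\dots,L$.
\begin{itemize}
\item[(I$_r$)] Every separated set $\mathcal F$ of level $r$ with $b$ bases has
\[ \Bigl|\bigcap_{T\in\mathcal F}A(T)\Bigr|=\bigl(\alpha_r^{|\mathcal F|}(L!)^{-b}+o(1)\bigr)K. \]
\item[(II$_r$)] For each prefix of a task of level $r$, the vertices of the factors can be given {\em tags} from a set of size $d^{O(1)}$, with the tag determining the name, so that the list of a task with this prefix is determined by $J$, its word, and the tags of its outer part.
\end{itemize}
The second property allows a union bound however many vertices the factors have.

\bigskip

{\bf The initial lists.} For each color $c$, word $t$ and $L$-set $I\subset[m]$, take independent uniformly random functions $\xi_{t,c}$ and $\psi_{I,c}$ from the names to $\F_p$ and $\Z_{L!}$ respectively. We evaluate them on vertices through their names. Number the orderings of each $L$-set by $\Z_{L!}$. For a task $T=(z,w,J)$ of level $0$, with word $t$ and $I=I(t,z)$, let $A(T)$ be the set of colors $c$ in the palette of $z$ for which
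\begin{equation}\label{start}
g_{t,z}(\xi_{t,c}(w))=0\quad\text{and}\quad\sum_{j\notin I}\psi_{I,c}(w_j)\text{ is the number of }J.
\end{equation}
Then (II$_0$) holds with the names as tags.

A separated set imposes one condition of the first kind for each task, and one of the second kind for each base. Each random function appears in at most two of these conditions, and then at different sequences of names. The conditions are therefore independent, and a color of the palette satisfies them all with probability $p^{-|\mathcal F|}(L!)^{-b}$. Different colors are independent, and there are only $d^{O(1)}$ systems of conditions. By the Chernoff Bound, we can fix the functions so that (I$_0$) holds.

In the same way we can also ensure the following for every vertex $y$ of the product, with word $t$, and every palette full at $t$.
\begin{itemize}
\item[(d)] For at most $2K/p^2$ colors $c$ of the palette do two of its forms $g_{t,z}$ vanish at $\xi_{t,c}(y)$.
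\end{itemize}
Indeed, by Lemma~\ref{select} this happens for a given color with probability $p^{-2}$.

\bigskip

{\bf Round $r$ of coloring.} Assume (I$_{r-1}$) and (II$_{r-1}$). Put $\gamma=\beta_r/L!$ and $M=m-L+1$. The tasks defining $C(X)$ form a separated set with $M$ bases and $q-1$ tasks on each, so $|C(X)|\sim\gamma^MK$ for every source of level $r$. In particular $C(X)$ is nonempty.

Let $T$ be a task of level $r$ with $N$ suppliers, and let $B(T)$ be the intersection of the lists of $\mathcal S(T)$. Then $|B(T)|\sim\gamma K$, and $C(X)\subset B(T)$ for each supplier $X$. Two distinct suppliers $X,X'$ have entries with different names in coordinate $j_r$. So the tasks defining $C(X)\cap C(X')$ form a separated set, with one base for $j=j_r$ and two for each other $j$. Hence $|C(X)\cap C(X')|\sim\gamma^{2M-1}K$.

Let $n_T(c)$ count the suppliers $X$ with $c\in C(X)$. Over $c\in B(T)$, these estimates show that $n_T(c)$ has mean $(1+o(1))N\gamma^{M-1}$ and mean square $(1+o(1))N^2\gamma^{2M-2}$. By Chebyshev's inequality,
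\begin{equation}\label{even}
n_T(c)=(1+o(1))N\gamma^{M-1}\quad\text{for all but $o(K)$ colors }c\in B(T).
\end{equation}

We choose the colors $c(X)$ separately for each prefix $\pi$ of a source of level $r$. The {\em code} of a source consists of $J'$, its word, and the names of its outer part. Take a prime $\ell=d^{O(1)}$ larger than both $d^2$ and the number of codes, and regard the codes as distinct elements of $\F_\ell$. Give each vertex $u$ of each factor an independent uniformly random polynomial $h_u$ over $\F_\ell$ of degree less than $2q^m$. For a source $X=(z,w,J')$ with prefix $\pi$, put
\[ h(X)=\sum_{j\notin J'}h_{w_j}(\text{code of }X). \]
View $h(X)$ as an integer in $[0,\ell)$, and let $c(X)$ be the element of $C(X)$ in position $h(X)$ modulo $|C(X)|$, using a fixed order on the colors.

Fix a vertex $v$ of a factor $G_j$. Let $\mathcal F$ be a separated set of level $r$ whose prefix is $\pi$ followed by $j,v$, and prescribe arbitrarily the polynomials on the outer parts of its tasks. These vertices lie outside $G_j$. Then
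\[ Y=\Bigl|\bigcap_{T\in\mathcal F}A(T)\Bigr| \]
is a function of $(h_u)_{u\in\Gamma(v)}$. For fixed $u$, the sources $X_{T,u}$ with $T\in\mathcal F$ have distinct codes, because $\mathcal F$ is separated. The values of $h_u$ at these at most $2q^m$ codes are independent and uniform. So the colors of all the suppliers of all tasks in $\mathcal F$ are independent, and each supplier $X$ picks each color of $C(X)$ with probability $(1+o(1))/(\gamma^MK)$.

By (\ref{types}) and (\ref{even}), all but $o(K)$ colors of $B(T)$ are picked by some supplier of $T$ with probability
\[ 1-\exp\Bigl(-\frac{N}{\gamma K}\Bigr)+o(1)=\theta_r+o(1), \]
and colors outside $B(T)$ are never picked. Therefore
\[ \mathbb EY=\sum_c\prod_{T\in\mathcal F}\bigl(1_{A(T^-)}(c)-\theta_r1_{B(T)}(c)\bigr)+o(K). \]
The sets $\mathcal S(T)$ for $T\in\mathcal F$ are disjoint, and their union is separated. On expanding the product, each term is an intersection over a separated set of level $r-1$ with the same $b$ bases as $\mathcal F$. By (I$_{r-1}$),
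\[ \mathbb EY=\bigl((\alpha_{r-1}-\theta_r\beta_r)^{|\mathcal F|}(L!)^{-b}+o(1)\bigr)K, \]
which is the value required in (I$_r$). Changing one $h_u$ changes $Y$ by at most $|\mathcal F|$. By Theorem~\ref{bdd},
\[ \mathbb P(|Y-\mathbb EY|\ge d^{2/3})\le\exp(-\Omega(d^{1/3})). \]

For fixed $\pi$ and $v$, property (II$_{r-1}$) shows that the function $Y$ is determined by the orderings and words of the tasks in $\mathcal F$, and the tags and prescribed polynomials on their outer parts. So only $d^{O(1)}$ different functions $Y$ arise. Let $E_v$ be the event that one of them differs from its mean by at least $d^{2/3}$. Since we range over all prescriptions, $E_v$ depends only on the polynomials on $\Gamma(v)$. Its probability is less than $d^{-\kappa-2}$.

By Corollary~\ref{local}, we can fix the polynomials for $\pi$ so that no $E_v$ occurs. Doing this for every $\pi$ gives (I$_r$). For a prefix extending $\pi$, let the new tag of $u$ be its old tag together with $h_u$. This gives (II$_r$).

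\bigskip

{\bf Counting the colors.} Let $x$ be a vertex of the product, with word $s$, and let $z$ be a center at distance $L-1$ from $s$. If $f_{s,z}(\xi(x))=0$, then exactly one active source with center $z$ is obtained from $x$ by erasing coordinates, since the values of $\psi$ determine $(r,J')$. Call it $X(x,z)$. If $f_{s,z}(\xi(x))=0$ for exactly one admitted center $z$, give $x$ the color $c(X(x,z))$. Color the other vertices arbitrarily.

Fix a vertex $y$ with word $t$. For a center $z$ at distance $L$ from $t$ and an ordering $J$ of $I(t,z)$, let $T_L=(z,y,J)$ and $T_{r-1}=T_r^-$. Let $U(z)$ be the union over $J$ of the sets $A(T_0)\setminus A(T_L)$. These $L!$ sets are disjoint by (\ref{start}). So (I$_0$), (I$_L$) and (\ref{used}) give
\[ |U(z)|\ge((1-\eps)^2-o(1))K/p. \]
If the palette of $z$ is full at $t$, then by (d) at least $(1-3\eps)K/p$ of these colors lie in no other $U(z')$. By (b) and (\ref{total}), the union $U$ of all the sets $U(z)$ satisfies
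\[ |U|\ge(1-\eps)P\cdot(1-2\eps)p\cdot(1-3\eps)K/p\ge(1-7\eps)md. \]

Each color of $U$ was picked by a supplier. It therefore equals $c(X(x,z))$ for some neighbor $x$ of $y$, with word $s$, where $x$ and $y$ have different labels in a coordinate $j\notin I(s,z)$. This is the actual color of $x$ unless $z$ is discarded at $s$, or $s$ is spoiled for $(t,\xi(y))$. By (a) and (c), there are at most $mq\cdot\eps p'+2mp'$ such exceptional pairs $(s,z)$. By (\ref{types}), each accounts for at most $(1+o(1))d/(qp')$ vertices $x$. So at most $4\eps md$ colors of $U$ are lost, and $y$ sees at least $(1-11\eps)md$ colors. This proves Lemma~\ref{near}. \qed

\bigskip

{\bf Supplying the missing colors.} We now deduce Theorem~\ref{main}, with $6\eps$ in place of $\eps$, for $\eps<1/10$. Let $R=\lceil1/\eps\rceil$ and $\eps'=\eps/(200R^2)$, and take $m$ from Lemma~\ref{near} for $\eps'$ and $2\kappa$. Let $\eta\le\eps/(m+2)$ be small. Some factor has positive minimum degree, so $D\ge1/\eta$ is as large as we wish.

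Greedily divide the factors into two groups whose products have minimum degree at least $\eps D$, and $m$ groups whose products have minimum degree at least $d=\lfloor(1-3\eps)D/m\rfloor$. This is possible because each group overshoots its target by at most $\eta D$, and leftover factors can join any group. Write $G=F\bx H$, where $H$ is the product of the first two groups. By Theorem~\ref{two}, $\chi_c(H)\ge\eps D/50$.

Delete arcs so that each of the other $m$ groups has all out-degrees $d$, and apply Lemma~\ref{near}. After adding fewer than $R$ unused colors, we have a coloring of $F$ with $k\ge(1-\eps')md$ colors, where $R$ divides $k$ and each vertex fails to see at most $b=\lfloor3\eps'D\rfloor$ of them. Write these colors as pairs $(a,i)\in\Z_R\times[k/R]$. Since $R^2b\le\eps D/50$, merging color classes gives a coupon coloring of $H$ by pairs $(e,l)\in\Z_R\times[Rb]$.

The colors of $G$ will be the pairs $(a,i)$ with $a\ne0$. For $x\in V(F)$, let $W(x)$ consist of those whose second entry is the second entry of a color that $x$ does not see. Then $|W(x)|\le Rb$. Suppose $x$ has color $(a,i)$ and $y\in V(H)$ has color $(e,l)$. If $a\ne e$, give $(x,y)$ the color $(a-e,i)$. If $a=e$, give it the $l$th member of $W(x)$, or any color if there is none.

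Let $(a',i')$ be a color with $a'\ne0$. If $x$ has a neighbor $x'$ of color $(a'+e,i')$, then $(x',y)$ has color $(a',i')$. Otherwise $(a',i')$ is the $l'$th member of $W(x)$ for some $l'$. In that case $y$ has a neighbor $y'$ of color $(a,l')$, and $(x,y')$ has color $(a',i')$. Thus every vertex sees every color, and
\[ \chi_c(G)\ge(1-1/R)k\ge(1-6\eps)D. \]
This proves Theorem~\ref{main}. \qed

\section{Concluding Remarks}

$\bullet$ We have not proved the injective half of the conjecture in~\cite{CKTV}. Our colorings repeat colors on a small fraction of each neighborhood, and some of this is deliberate, since the color of a source ignores its erased coordinates. For the same reason the method gives no error-correcting codes.

\bigskip

$\bullet$ The proof gives a very slow rate of convergence in Corollary~\ref{powers} and Theorem~\ref{turan}. We do not know the order of $r\cdot t(r+1,r)-1$.

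\bigskip

$\bullet$ Let $c_m$ be the lower limit, as $d\to\infty$, of the minimum of $\chi_c(G^m)/(md)$ over $d$-regular graphs $G$. Then $c_1=0$ by~\cite{CKTV}, while our results give $c_2\ge1/80$ and $c_m\to1$. The value of $c_2$ is left open.

\end{document}
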